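\documentclass[a4paper,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\def\C{{\mathbb{C}}}
\def\Q{{\mathbb{Q}}}
\def\R{{\mathbb{R}}}
\def\Z{{\mathbb{Z}}}
\def\P{{\mathbb{P}}}
\def\HH{{\mathbb{H}}}
\def\EE{{\mathbb{E}}}
\def\O{{\mathcal{O}}}
\def\X{{\mathcal{X}}}
\def\Y{{\mathcal{Y}}}
\def\M{{\mathcal{M}}}
\def\T{{\mathcal{T}}}
\def\CH{{\mathrm{CH}}}
\def\NS{{\mathrm{NS}}}
\def\SL{{\mathrm{SL}}}
\def\ind{{\mathrm{ind}}}
\def\tr{{\mathrm{tr}}}
\def\dep{{\mathrm{dep}}}
\def\div{{\mathrm{div}}}
\def\Qb{{\overline{\mathbb{Q}}}}
\def\Kb{{\overline{K}}}

\begin{document}
\title[Higher Chow cycles on $K3$ surfaces]{Higher Chow cycles on $K3$ surfaces and the transcendence of their regulators}
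\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the indecomposable part of $\CH^2(X,1)$ has infinite rank for every complex projective $K3$ surface $X$ and that, for all but countably many $X$, the values of the transcendental regulator generate a field of infinite transcendence degree.
We also show that Sato's cycles on Eisenstein $K3$ surfaces have non-torsion regulator at every point of a Zariski open set.
The proofs combine the lifting of chains of rational curves with functional transcendence.
\end{abstract}
\maketitle

\section{Introduction}
Bloch's higher Chow groups $\CH^p(X,q)$ are related to the higher $K$-theory of a smooth variety as the classical Chow groups are to $K_0$.
Their size is hard to determine already for $(p,q)=(2,1)$, and $K3$ surfaces have been the main testing ground.
Collino \cite{Co} proved that the image of the regulator is not finitely generated for a very general quartic.
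Chen and Lewis \cite{CL} found indecomposable cycles on general polarized $K3$ surfaces, and Chen, Doran, Kerr and Lewis \cite{CDKL} showed that the transcendental regulator is non-zero for very general members of general lattice polarized families.
Explicit cycles in families are given in \cite{MS} and \cite{Sre}, and arithmetic constructions on products of elliptic curves in \cite{Mil} and \cite{Spi}.

An \textit{Eisenstein $K3$ surface} is a $K3$ surface with a non-symplectic automorphism $\sigma$ of order $3$.
Such pairs fall into finitely many types $(r,a)$, with moduli spaces $\M_{r,a}$ of dimension $10-r/2$.
For nine of these types, Sato \cite{Sato} constructed a $(2,1)$-cycle $\xi$ and proved that $\xi$ and $\sigma_*\xi$ have linearly independent indecomposable parts on a very general member.
Thus the indecomposable part has rank at least $2$ there.
Our main theorem is the following.

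\begin{thm}\label{main}
Let $X$ be a complex projective $K3$ surface, for instance an Eisenstein $K3$ surface of any type.
\begin{enumerate}
\item The indecomposable part of $\CH^2(X,1)$ has infinite rank.
\item Unless $X$ belongs to a certain countable set of isomorphism classes, the values of its transcendental regulator generate a field of infinite transcendence degree over $\Q$.
In particular, the image of this regulator has infinite rank.
\end{enumerate}
\end{thm}

The \textit{indecomposable part} $\CH^2(X,1)_\ind$ is the cokernel of $\mathrm{Pic}(X)\otimes\C^\times\to\CH^2(X,1)$.
The \textit{transcendental regulator} of a cycle is the integral of the holomorphic $2$-form over a $2$-chain attached to the cycle, taken modulo periods.
By (2), the transcendence statement holds for a very general member of any non-isotrivial family.

We also determine more closely where a given family of cycles is indecomposable.
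Let $\nu_E$ be Sato's regulator with values in the Eisenstein Jacobian (\S\ref{secreg}).

\begin{thm}\label{general}
Let $r\le18$, and let $(\X,\sigma)\to S$ be a family of Eisenstein $K3$ surfaces of type $(r,a)$ over an irreducible variety, with $S\to\M_{r,a}$ dominant and generically finite.
Let $\xi\in\CH^2(\X,1)$, and assume that $\nu_E(\xi_s)$ is non-torsion for a very general $s$.
Then there is a non-empty Zariski open set $S^\circ\subset S$ with the following properties.
\begin{enumerate}
\item $\nu_E(\xi_s)$ is non-torsion for every $s\in S^\circ$.
\item Let $S^\dep$ be the set of $s\in S^\circ$ for which $\xi_s$ and $\sigma_*\xi_s$ are linearly dependent in $\CH^2(\X_s,1)_\ind\otimes\Q$.
Then $S^\dep$ contains no point with Picard number $r$, and it contains only finitely many points with a given discriminant of $\NS(\X_s)$.
\item If $(\X,\sigma)\to S$ and $\xi$ are defined over $\Qb$, then $S^\dep\subset S(\Qb)$.
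\end{enumerate}
\end{thm}

This applies to Sato's cycles by \cite[Propositions 5.1 and 6.4]{Sato}: take for $S$ a finite cover of a slice for the action of $(\mathrm{PGL}_2)^2$ on the relevant component of his parameter space.
By Corollary \ref{triangular} and (\ref{loop}) below, cycles satisfying the hypothesis exist for all types with $r\le18$.

Two natural statements are not proved here.
One expects no exceptions in Theorem \ref{main}(2), but our exceptional set is not explicit and might contain all surfaces defined over $\Qb$.
For those, the question leads to irrationality problems (cf.\ \cite[\S7]{CDKL}).
One also expects that $S^\dep$ is not Zariski dense.

Our cycles are supported on rational curves.
At a place where the Picard number jumps, we build a rigid chain of rational curves on the special fiber and lift it.
This follows the method of Bogomolov--Hassett--Tschinkel \cite{BHT} and Li--Liedtke \cite{LL}, developed further in \cite{CGL}.
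The regeneration theorem of \cite{CGL} excludes uniruled special fibers.
We handle them by choosing curves of degree $O(\sqrt p)$ in characteristic $p$.
The order of the components in the chain forces the cycle to have non-zero boundary.
Detecting indecomposability by the boundary is the method of \cite{Mil}, \cite{Spi} and \cite{Sre}.

The second step turns boundaries into monodromy of normal functions and applies an Ax--Schanuel inequality.
For Theorem \ref{general} we apply the same inequality on $S\times\overline S$ to the zeros of the real regulator.
The closest earlier results of this kind are those of Acu\~na--Akman--Kerr \cite{AAK}, who prove finiteness of the zero locus of a real regulator for certain $K_2$-classes on curves, and of Kerr--Tayou \cite{KT} on positive-dimensional torsion loci.

Section 2 collects known results.
In Section 3 we construct the chains, and in Section 4 the cycles.
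Section 5 treats the monodromy of normal functions.
Theorem \ref{main} is proved in Section 6 and Theorem \ref{general} in Section 7.

\subsection*{Conventions}
We put $\zeta=\exp(2\pi\sqrt{-1}/3)$.
A rational curve is an integral curve with normalization $\P^1$.
Variations of Hodge structure have rational coefficients, are (graded) polarizable and contain a flat lattice.

\section{Preliminaries}
This section fixes notation and states the results that we quote.

\subsection{$K3$ surfaces}
Let $Y$ be a $K3$ surface over an algebraically closed field of characteristic $p\ge0$.
\begin{itemize}
\item[(K1)] Every non-zero effective class on $Y$ contains a sum of rational curves \cite[Theorem 1.1]{LL}.
\item[(K2)] If $p=0$, then $Y$ contains rational curves of unbounded degree \cite[Theorem A]{CGL}.
\item[(K3)] If $Y$ is uniruled, then $p>0$ and the Picard number is $22$ \cite{Shi}. In this case, for $p>3$, the group $\NS(Y)^\vee/\NS(Y)$ is killed by $p$ \cite{Art}, \cite[Chapter 17]{Huy}.
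\end{itemize}

For a complex Eisenstein $K3$ surface $(X,\sigma)$ we normalize $\sigma^*=\zeta$ on $H^{2,0}$.
Let $L\subset H^2(X,\Z)$ be the invariant lattice and $E=L^\perp$.
The type is defined by $r=\operatorname{rank}L$ and $E^\vee/E\simeq(\Z/3\Z)^a$.
Put $n=10-r/2$.
Then $E_\C=V\oplus\overline V$, where the $\zeta$-eigenspace $V$ is isotropic of dimension $n+1$.
The space $\M_{r,a}$ is Zariski open in an arithmetic quotient of a ball in $\P(V)$.
We have $L\subset\NS(X)$, with equality for a very general member \cite[\S2.1]{Sato}.

\subsection{Higher Chow cycles and their boundaries}\label{secplace}
A $(2,1)$-cycle on a smooth surface is represented by a sum $\sum_j(C_j,f_j)$, where $f_j$ is a non-zero rational function on an integral curve $C_j$ and $\sum_j\div(f_j)=0$.
The decomposable cycles are generated by the $(C,\alpha)$ with $\alpha$ constant.

Let $S$ be either a smooth irreducible complex variety or a non-empty open subscheme of the spectrum of the ring of integers of a number field.
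Let $K$ be its function field, $\X\to S$ a smooth projective family of $K3$ surfaces, and $X=\X_{\Kb}$.
A \textit{place} $v$ is a valuation of $\Kb$ extending the valuation of a prime divisor of $S$.
``Almost all places'' means those over all but finitely many prime divisors.
Let $X_v$ be the fiber over the residue field $k_v$ of $v$, which is algebraically closed.
Specialization embeds $\NS(X)$ in $\NS(X_v)$.
We call $v$ a \textit{jumping place} if the ranks differ.

The localization sequence gives a homomorphism
\[
\partial_v:\CH^2(X,1)\longrightarrow\NS(X_v)_\Q/\NS(X)_\Q .
\]
To compute it, define $\sum(C_j,f_j)$ over a finite extension of $K$, take the sum of the divisors of the $f_j$ on the closures of the $C_j$, and divide by the ramification index.
The map $\partial_v$ kills decomposable cycles, and a given cycle is killed by $\partial_v$ for almost all $v$.

\subsection{The regulator map}\label{secreg}
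For a complex projective $K3$ surface $X$ we have the regulator \cite{KLM}
\[
\nu:\CH^2(X,1)\longrightarrow H^2(X,\C)/(F^2+H^2(X,\Z)).
\]
It sends decomposable cycles into the image of $\NS(X)_\C$.
Pairing with a non-zero holomorphic $2$-form $\omega$ gives the transcendental regulator $\Phi$.
It takes values in $\C$ modulo the periods of $\omega$ and kills decomposable cycles.
Let $\mathcal K(X)\subset\C$ be the field generated by all representatives of all values of $\Phi$.
This is the field in Theorem \ref{main}(2).
Rescaling $\omega$ changes its transcendence degree by at most one.
For an Eisenstein $K3$ surface, $\nu_E$ is the projection of $\nu$ to $E_\C/(F^2+E^\vee)$.

\subsection{Normal functions}\label{secnf}
Let $\HH$ be a variation of Hodge structure of weight $2$ on a smooth irreducible complex variety $S$.
A \textit{normal function} $\nu$ in $\HH$ is an admissible extension $0\to\HH\to\mathbb M\to\Q(-2)\to0$.
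On a simply connected open set $\Delta\subset S$, identify the fibers of $\HH$ with one vector space $H$ and choose a rational splitting of $\mathbb M$.
The Hodge filtration of $\mathbb M$ is then a holomorphic map
\[
\varphi(t)=\bigl(F^\bullet_tH,\ \tilde\nu(t)+F^2_tH\bigr),\qquad \tilde\nu(t)\in H_\C,
\]
to a flag variety.
The monodromy acts by affine transformations of $H$.
Let $G$ be the identity component of its Zariski closure, and let $U\subset H$ be the subgroup of translations in $G$.
We use the following facts.
\begin{itemize}
\item[(H1)] The Mumford--Tate group of $\mathbb M$ is constant outside a countable union of proper algebraic subvarieties \cite{BPS}. At the remaining points, called Hodge generic, it contains $G$ as a normal subgroup \cite[Theorem 1]{And}.
\item[(H2)] The group $G/U$ is semisimple. The monodromy invariants of an admissible variation form a constant subvariation (the theorem of the fixed part; see \cite{And}).
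\item[(H3)] $S$ is covered by finitely many simply connected open sets on which $\varphi$ is definable in the o-minimal structure $\R_{\mathrm{an},\exp}$ \cite{BBKT}.
\end{itemize}

Now let $\X\to S$ be as in \S\ref{secplace}, with $S$ complex.
After a dominant \'etale base change, $\NS(X)$ and a given $\xi\in\CH^2(X,1)$ are defined over $S$.
Let $\HH_\tr$ be the orthogonal complement of $\NS(X)$ in the second cohomology.
It is an irreducible variation, because its very general fiber is the transcendental Hodge structure of a $K3$ surface.
The regulator of $\xi$ defines a normal function in $\HH_\tr$.
After shrinking $S$ it is admissible, being a subquotient of the cohomology of the complement of the support of $\xi$.
Its monodromy cocycle is induced by the Betti class of $\xi$, and cycle classes commute with the boundary maps of localization sequences.
Hence a small loop around the divisor given by a place $v$ acts by
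\begin{equation}\label{loop}
\tilde\nu\longmapsto\tilde\nu+c\,\partial_v\xi\qquad(c\in\Q^\times),
\end{equation}
where $\NS(X_v)_\Q/\NS(X)_\Q$ is embedded in $H_\tr$ by orthogonal projection.

\section{Chains of rational curves}
In this section we construct rigid stable maps to the fibers $X_v$ at jumping places.

\subsection{Rigidity and lifting}
Let $Y$ be a $K3$ surface over an algebraically closed field $k$ of characteristic $p\ge0$.
Let $f:T\to Y$ be a morphism from a connected projective nodal curve of arithmetic genus $0$.
For a closed point $z\in T$ put
\[
\delta_f(z)=\sup_j\,\dim_k\operatorname{Coker}\bigl(\O_{Y,f(z)}\to\O_{T,z}/\mathfrak m_z^j\bigr).
\]
Suppose that $f$ is birational on each component and that the two branches at each node have distinct images.
Then $\delta_f(z)$ is at most the $\delta$-invariant of any reduced curve containing the image of the germ $(T,z)$.
Conversely, suppose that $\delta_f$ is finite everywhere.
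Then each component is an unramified cover of the normalization of its image, hence isomorphic to it, and the branches at each node have distinct images.

For non-uniruled $Y$ the next lemma is contained in \cite[\S2]{LL}.
The uniruled case is a variant of Tate's theorem on genus change \cite{Tate}; compare \cite{IIL}.

\begin{lem}\label{rigid}
Assume that $\delta_f(z)<\infty$ for all $z$.
If $Y$ is uniruled, assume moreover that $4\delta_f(z)<p$ for all $z$.
Then $f$ is an isolated point of the moduli space of stable maps to $Y$.
\end{lem}
\begin{proof}
Otherwise there is a deformation $\T\to Y$ over $k[[t]]$ whose geometric generic fiber $f':T'\to Y_\Omega$ is not defined over $k$.
After a finite base change, a given point $z'\in T'$ extends to a section with ideal $I$, specializing to some $z\in T$.
The cokernel of $\O_{Y,f(z)}\otimes k[[t]]\to\O_\T/I^j$ is a finite $k[[t]]$-module, and its reduction modulo $t$ has dimension at most $\delta_f(z)$.
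Hence $\delta_{f'}(z')\le\delta_f(z)$.

Thus $T'$ is obtained by gluing normalizations of rational curves at points over the singular locus of $f'(T')$.
If all these curves were defined over $k$, so would be $f'$.
Therefore some component $g:\P^1_\Omega\to Y_\Omega$ has an image not defined over $k$.
So $Y$ is uniruled, and $4\delta_g<p$ everywhere.

Embed $Y$ in a projective space.
Choose the coordinate $u$ on $\P^1$ so that $g$ meets a hyperplane defined over $k$ transversally at $u=0,1,\infty$.
Write the affine coordinates of $g$ as reduced fractions in $u$ with monic denominators.
Their coefficients generate a finitely generated extension $F\ne k$ of $k$, which has a non-zero $k$-derivation $\vartheta$.
Extend it to the separable closure $F^s$, and put $\vartheta u=0$.
For a symplectic form $\omega$ on $Y$, the regular $1$-form $\omega(\vartheta g,dg)$ on $\P^1$ vanishes.
Hence there is $q\in F(u)$ such that the derivation
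\[
\mathcal D=\vartheta-q\,\frac{d}{du}
\]
kills $g^*\O_Y$.
The vector field $q\,d/du$ vanishes at $0,1,\infty$, as we see by applying $\mathcal D$ to a local equation of the hyperplane.

Suppose that $q$ has a pole of order $e\ge1$ at $u_0$.
Then $dg$ vanishes at $u_0$.
The orders at $u_0$ of the functions regular at $g(u_0)$ form a semigroup with $\delta_g(u_0)$ gaps.
Let $c-1$ be its largest gap, so that $2\le c\le2\delta_g(u_0)<p$.
Since some function has order $c$, the differential $dg$ vanishes to order less than $p$ at $u_0$.
The zero divisor of $dg$ is defined over $F$, so $u_0\in F^s$.
The image of the local ring of $Y_{F^s}$ in $F^s[[u-u_0]]$ is stable under $\mathcal D$, and $\mathcal D$ lowers any order prime to $p$ by exactly $e+1$.
Applying this to an element of order $c$ gives $e+1\le c$.
Hence $c+e<2c<p$.
Applying it to an element of order $c+e$ now gives an element of order $c-1$, a contradiction.

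So $q\,d/du$ is a regular vector field with three zeros, and $q=0$.
Then $\vartheta$ kills the coordinates of $g$, and hence their coefficients.
This contradicts $\vartheta\ne0$.
\end{proof}

\begin{lem}\label{lift}
Let $O$ be a complete discrete valuation ring of characteristic $0$ with residue field $k$, and let $\Y/O$ be a smooth projective lift of $Y$.
Let $f:T\to Y$ be an isolated stable map of genus $0$.
Assume that $\beta=f_*[T]$ extends to $\Y$ and that $\beta\cdot h\ne0$ in $k$ for some $h\in\NS(Y)$.
Then $f$ lifts to a stable map to $\Y$ after a finite extension of $O$.
\end{lem}
\begin{proof}
We follow \cite[proof of Theorem 19]{BHT}.
Let $\Lambda=W(k)$ if $p>0$, and $\Lambda=k$ otherwise.
Let $R=\Lambda[[t_1,\dots,t_{20}]]$ be the deformation ring of $Y$.
The deformation ring $R_\beta$ of $(Y,\beta)$ is cut out by one equation \cite{Del}.
It is formally smooth over $\Lambda$ of relative dimension $19$, because $\beta\cdot h\ne0$ implies $c_1(\beta)\neq0$ in $H^1(Y,\Omega^1_Y)$.

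Let $R_f$ be the deformation ring of $(Y,f)$.
Stable maps of genus $0$ to $Y$ have expected dimension $-1$, so $\dim R_f\ge\dim R-1=\dim R_\beta$.
A deformation of $f$ deforms the line bundle $\det f_*\O_T$, so $R_f$ is an $R_\beta$-algebra.
It is finite over $R_\beta$ since $f$ is isolated.
As $R_\beta$ is a domain, $\operatorname{Spec}R_f\to\operatorname{Spec}R_\beta$ is surjective.
Hence the map $R_\beta\to O$ given by $\Y$ extends to $R_f$ after a finite extension of $O$.
The resulting formal stable map is algebraic by Grothendieck's existence theorem.
\end{proof}

\subsection{The chains}
We return to the setting of \S\ref{secplace} and fix an ample class $h$ on $X$.
For almost all $v$ it is ample on $X_v$.
A subscript $v$ denotes reduction.

\begin{lem}\label{frame}
There are reduced curves $A\subset B$ on $X$, with $A$ a connected union of rational curves, such that the following hold for almost all $v$.
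\begin{enumerate}
\item The components of $B$ have distinct integral reductions.
\item The normalization of any integral curve $R\subset X_v$ not contained in $B_v$ has at least two points over $A_v$.
\item $A_v=A'_v\cup A_{0,v}$, where $A'_v$ is connected and $A_{0,v}$ is a further component having two distinct branches which meet $A'_v$.
\end{enumerate}
\end{lem}
\begin{proof}
Consider the rational functions on $X$ whose divisors are supported on rational curves.
Since $\mathrm{Pic}(X)$ is finitely generated, all but finitely many rational curves occur in such divisors.
If these functions generated a field of transcendence degree at most one, those curves would lie in the fibers of a single pencil and have bounded degree.
By (K2), there are therefore two algebraically independent such functions $g_1,g_2$.

Let $A'$ be the union of the supports of their divisors and of a sum of rational curves in $|h|$.
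It is connected.
Let $B'$ be the union of $A'$ and the support of the divisor of $dg_1\wedge dg_2$.
Choose a rational curve $A_0\not\subset B'$, and put $A=A'\cup A_0$ and $B=B'\cup A_0$.

For almost all $v$, (1) holds, the $g_i$ are units on $X_v\setminus A'_v$, and $dg_1\wedge dg_2$ has no zero on $X_v\setminus B'_v$.
On an integral curve not contained in $B'_v$, one of the $g_i$ is then non-constant, so it has a zero and a pole on the normalization.
This gives (2) and (3).
\end{proof}

\begin{prop}\label{chain}
For almost all jumping places $v$, there are a class $w\in\NS(X_v)$ orthogonal to $\NS(X)$, a chain $T=T_1\cup\dots\cup T_l$ of $l\ge2$ projective lines, and a map $f:T\to X_v$ with the following properties.
\begin{enumerate}
\item $\beta=f_*[T]$ lies in $\NS(X)$, and $\beta\cdot h\ne0$ in $k_v$.
\item $w\cdot f_*[T_1+\dots+T_i]>0$ for $1\le i<l$.
\item Neither $T_1$ nor $T_l$ is mapped into $A_v$, and each of them contains a smooth point of $T$ mapped to $A_v$.
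\item $f$ is an isolated stable map.
\end{enumerate}
\end{prop}
\begin{proof}
Let $p$ be the characteristic of $k_v$.
Discarding finitely many prime divisors of $S$, we may assume that $p=0$ or that $p$ exceeds any given constant.
The implied constants below do not depend on $v$.

\textit{Step 1: the new curves.}
The orthogonal complement $N_v$ of $\NS(X)$ in $\NS(X_v)$ is non-zero and negative definite.
Let $w$ be a shortest non-zero vector in it, and let $b$ be the least positive integer with $b^2h^2>-w^2$.
By Riemann--Roch, $bh+w$ and $bh-w$ are effective.
Write each of them as a sum of the largest possible number of non-zero effective classes.
By (K1), each summand is the class of a rational curve $R$.
We have
\begin{equation}\label{small}
h\cdot R\le bh^2,\qquad R^2<2h\cdot R .
\end{equation}
Indeed, if $R^2\ge2h\cdot R$, the Hodge index theorem gives $h\cdot R\ge2h^2$.
Then $R-h$ has positive square and positive degree, so it is effective, contrary to maximality.

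Discard the curves contained in $B_v$, whose classes lie in $\NS(X)$.
Call the remaining ones $R_1,\dots,R_m$, with repetitions, and order them so that $w\cdot R_j$ is non-increasing.
Then $\sum[R_j]\in\NS(X)$, so $\sum w\cdot R_j=0$.
The terms of this sum are not all zero, because $w\cdot(bh+w)\ne0$.
Hence $m\ge2$ and
\begin{equation}\label{partial}
w\cdot(R_1+\dots+R_j)>0\qquad(1\le j<m).
\end{equation}

\textit{Step 2: the uniruled case.}
Suppose that $X_v$ is uniruled, and let $d=|\operatorname{disc}\NS(X)|$.
The lattice $N_v^\vee$ is the orthogonal projection of $\NS(X_v)^\vee$, and $d\,\NS(X_v)\subset\NS(X)\oplus N_v$.
By (K3), $pd\,N_v^\vee\subset N_v$.
Minkowski's theorem now gives $-w^2=O(p)$, so $b=O(\sqrt p)$.
For a fixed $c$ the class $ch-A$ is ample on $X$, and hence on almost all $X_v$.
So (\ref{small}) gives $(A_v+R_j)^2=O(\sqrt p)$.
The curve $A_v\cup R_j$ has a bounded number of components, so by adjunction its total $\delta$-invariant is $O(\sqrt p)$.
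We may therefore assume that it is less than $p/4$.

\textit{Step 3: joining the curves.}
Let $\Pi\subset A_v$ consist of the singular points of $A_v$ and its intersection points with the $R_j$.
Form a bipartite graph whose vertices are the points of $\Pi$ and the components of $A_v$.
Its edges are the branches of $A_v$ at points of $\Pi$, each joining its point to its component.
This graph is connected, and it contains a simple cycle $\lambda$ by Lemma \ref{frame}(3).

Any two points of $\Pi$, possibly equal, are joined by a path of positive length without backtracking.
Namely, follow a shortest path to $\lambda$, go around $\lambda$ at least once, and leave by a shortest path.
Such a path defines a chain of normalizations of components of $A_v$.
Each member has two distinct marked points, and consecutive members meet along distinct branches.

By Lemma \ref{frame}(2), choose distinct points $x_j,y_j$ over $A_v$ on the normalization of $R_j$.
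For $1\le j<m$, join $y_j$ to $x_{j+1}$ by a chain as above.
This defines $f:T\to X_v$, with $\beta\in\NS(X)$.
One more turn around $\lambda$ increases $\beta\cdot h$ by a positive integer not exceeding $A\cdot h$.
So we can arrange (1).
The components of $A_v$ are orthogonal to $w$, so (2) follows from (\ref{partial}).
The points $x_1$ and $y_m$ give (3).
Every germ of $T$ is mapped into one of the curves $A_v\cup R_j$, with distinct branches at the nodes.
Hence (4) follows from Step 2 and Lemma \ref{rigid}.
\end{proof}

\section{Construction of cycles}
We keep the setting of \S\ref{secplace} and turn the chains into $(2,1)$-cycles.

\begin{prop}\label{cycle}
For almost all jumping places $v$, there is $\xi\in\CH^2(X,1)$ with $\partial_v\xi\ne0$.
\end{prop}
\begin{proof}
Take $w$ and $f$ from Proposition \ref{chain}.
Let $K'$ be a finite extension of $K$ over which $\NS(X)$ and the components of $A$ are defined.
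Let $O$ be the completed valuation ring of the inertia field of $v$ over $K'$.
Its residue field is $k_v$.
By Lemma \ref{lift}, after a finite extension of $O$, the map $f$ lifts to $\tilde f:\T\to\X_O$.

If the $i$-th node of $T$ were not smoothed, the class $f_*[T_1+\dots+T_i]$ would lift and so lie in $\NS(X)$.
This contradicts Proposition \ref{chain}(2).
Hence the generic fiber of $\T$ is smooth of genus $0$, and the $i$-th node has local equation $xy=\varpi^{e_i}$, with $\varpi$ a uniformizer and $e_i\ge1$.

The pull-back of the closure of $A$ is a divisor which is flat over $O$ near the two points in Proposition \ref{chain}(3).
Extending $O$ again, we obtain sections $P,Q$ of $\T$ through smooth points of $T$ on $T_1$ and $T_l$ respectively, both mapped into the closure of $A$.
Choose a rational function $g$ on $\T$ with
\[
\div_\T(g)=P-Q+\sum_i n_iT_i .
\]
On the normal surface $\T$ we have $T_i\cdot T_{i+1}=1/e_i$.
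Intersecting with $T_1+\dots+T_i$ gives $n_i-n_{i+1}=e_i$.
Since $w\cdot\beta=0$, summation by parts yields
\begin{equation}\label{positive}
w\cdot\sum_i n_if_*[T_i]=\sum_{i<l}e_i\;w\cdot f_*[T_1+\dots+T_i]>0 .
\end{equation}

Let $C$ be the image of the generic fiber of $\T$, and let $g_C$ be the norm of $g$ to $C$.
Rational curves on $X$ do not move, so $C$ is defined over $\Kb$.
Since $C\not\subset A$, the images of $P$ and $Q$ on its normalization are defined over $\Kb$ as well.
Multiplying $g_C$ by a constant, we may therefore define it over $\Kb$.
This changes its vertical divisor only by a multiple of $[C]\in\NS(X)$.

As $A$ is a connected union of rational curves, there are functions $f_j$ on its components $A_j$ with $\sum\div(f_j)=\tilde f(Q)-\tilde f(P)$.
Put
\[
\xi=(C,g_C)+\sum_j(A_j,f_j).
\]
The $A_j$ have integral reductions, so the vertical divisors of the $f_j$ lie in $\NS(X)_\Q$.
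Hence $w\cdot\partial_v\xi$ is a positive multiple of (\ref{positive}).
\end{proof}

\begin{cor}\label{triangular}
Assume that $K$ is a number field, or that $S$ is complex and the period map of $\X\to S$ is non-constant.
Then there are cycles $\xi_1,\xi_2,\ldots\in\CH^2(X,1)$ and places $v_1,v_2,\dots$ such that
\[
\partial_{v_j}\xi_j\ne0,\qquad \partial_{v_j}\xi_i=0\quad(i<j).
\]
\end{cor}
\begin{proof}
There are jumping places over infinitely many prime divisors of $S$.
For number fields this is Tayou's theorem \cite[Theorem 1.1]{Tay}, which extends \cite{SSTT}.
In the complex case, the points where the Picard number jumps are dense in $S$ \cite{Ogu}.
They form a countable union of algebraic divisors, since a class is of type $(1,1)$ exactly where one period vanishes.

Given $\xi_1,\dots,\xi_{j-1}$, we can thus choose a jumping place $v_j$ at which their boundaries vanish and Proposition \ref{cycle} applies.
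\end{proof}

\section{Monodromy of normal functions}
In this section we use the notation of \S\ref{secnf}, and we assume that $\HH$ has no non-zero subvariation with finite monodromy.

\begin{lem}\label{group}
The subspace $U$ defines a subvariation of $\HH$, and the Lie algebra $\mathfrak g$ of $G$ satisfies $[\mathfrak g,\mathfrak g]=\mathfrak g$.
If $U=0$, then $\nu$ is torsion.
\end{lem}
\begin{proof}
The subspace $U$ is stable under monodromy.
By (H1) it is stable under the generic Mumford--Tate group, so it is a subvariation.
By (H2) and our assumption, the semisimple group $G/U$ has no invariants in $H$.
Hence $[\mathfrak g,U]=U$, and $[\mathfrak g,\mathfrak g]=\mathfrak g$.
If $U=0$, the semisimple group $G$ has a unique fixed point in the affine space $H$.
This point is then fixed by the whole monodromy group, and by (H2) it splits $\mathbb M$.
\end{proof}

The next lemma is a form of the Ax--Schanuel theorem for variations of mixed Hodge structure \cite{Chiu}, \cite{GK}.
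We include a short proof, which follows the method of Bl\'azquez-Sanz, Casale, Freitag and Nagloo \cite{BCFN}.

\begin{lem}\label{AS}
Let $Z\subset\Delta$ be a connected complex submanifold of positive dimension which is Zariski dense in $S$.
Let $\Y$ be the Zariski closure of $\varphi(Z)$.
Then for every $t\in Z$, the subvariety $\{g\in G_\C: g\varphi(t)\in\Y\}$ has codimension less than $\dim S$ at the identity.
\end{lem}
\begin{proof}
We work with complex points.
Passing to a finite \'etale cover, we may assume that the monodromy lies in $G$.
The flat bundle of $\mathbb M$ has an algebraic structure with regular singularities, in which the flat tensors and the Hodge filtration are algebraic.
The flat frames therefore generate an algebraic principal $G$-bundle $P\to S$ with an algebraic connection form $\theta$.
Over $\Delta$, write the points of $P$ as $y(t)c$, with $y$ the chosen flat frame and $c\in G$.
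Then $\theta=c^{-1}dc$, and the map $y(t)c\mapsto c^{-1}\varphi(t)$ is the restriction of an algebraic map on $P$.

Let $W\subset P$ be the Zariski closure of $y(Z)$.
It is irreducible, it dominates $S$, and the algebraic map above sends it into $\Y$.
Its fiber over $t$ has dimension at least $\dim W-\dim S$ at $y(t)$.
So it suffices to prove that $\dim W>\dim G$.

Let $W^\circ$ be the open set of smooth points of $W$ at which $\theta|_W$ has maximal rank.
The assignment $x\mapsto\theta(T_xW)$ is a morphism from $W^\circ$ to a Grassmannian of $\mathfrak g$.
Near a point of $y(Z)\cap W^\circ$, the map $c$ has constant rank, so $\theta(T_xW)$ depends only on $c(x)$.
Now $c=1$ on $y(Z)$, and every non-empty open subset of $y(Z)$ is Zariski dense in $W$.
Hence the morphism is constant, with value $\mathfrak h$, say.
The equation $d\theta=-\frac12[\theta,\theta]$ shows that $\mathfrak h$ is a Lie subalgebra.

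Along a loop in $W^\circ$ based on $y(Z)$, the continuation of $c$ stays in the connected Lie subgroup with Lie algebra $\mathfrak h$.
The image of $\pi_1(W^\circ)$ has finite index in $\pi_1(S)$, so this subgroup is Zariski dense in $G$.
It follows that $\mathfrak h$ is an ideal.
The subgroup then acts trivially on $\mathfrak g/\mathfrak h$, so $G$ does too, and $\mathfrak g/\mathfrak h$ is abelian.
By Lemma \ref{group}, $\mathfrak h=\mathfrak g$.
Since $\theta$ vanishes on $y(Z)$, we get $\dim W\ge\dim G+\dim Z$.
\end{proof}

\section{The main theorem}
We first treat very general members of an arbitrary family, and then deduce Theorem \ref{main}.

\begin{prop}\label{verygeneral}
Let $\X\to S$ be a smooth projective family of $K3$ surfaces over a smooth irreducible complex variety, with non-constant period map.
For all $s$ outside a countable union of proper algebraic subvarieties, $\mathcal K(\X_s)$ has infinite transcendence degree.
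\end{prop}
\begin{proof}
Take $\xi_i$ and $v_i$ from Corollary \ref{triangular}, and fix $m$.
Choose a dominant \'etale map $S_m\to S$ over which $\xi_1,\dots,\xi_m$ define a normal function in $\HH=\HH_\tr^{\oplus m}$.
The irreducible variation $\HH_\tr$ has infinite monodromy by (H2), so Section 5 applies.

By (\ref{loop}), $U$ contains for each $j$ a vector whose first $j-1$ entries vanish and whose $j$-th entry does not.
Since $U$ is a subvariation and $\HH_\tr$ is irreducible, it follows that $U=H_\tr^{\oplus m}$.

Cover $S_m$ by countably many balls $\Delta$, each with a rational vector $e\in H_\tr$ such that $\langle e,\omega_t\rangle\ne0$ on $\Delta$.
Here $\omega_t$ generates $F^2_tH_\tr$.
Define
\[
\psi:\Delta\to\C^m,\qquad \psi(t)=\left(\frac{\langle\tilde\nu_i(t),\omega_t\rangle}{\langle e,\omega_t\rangle}\right)_{1\le i\le m}.
\]
The coordinates of $\psi(t)$ lie in $\mathcal K(\X_t)$.
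We have $\psi=\Psi\circ\varphi$, where $\Psi$ is the rational map given by the same formula.
As $U=H_\tr^{\oplus m}$, the map $g\mapsto\Psi(g\varphi(t))$ is a submersion at the identity of $G_\C$.

Let $Y\subset\C^m$ be a subvariety defined over $\Qb$ of codimension at least $\dim S$.
The analytic set $\psi^{-1}(Y)$ is a countable union of connected submanifolds.
By Lemma \ref{AS} and the submersion property, none of them is Zariski dense in $S_m$.
There are only countably many pairs $(\Delta,Y)$.
Hence, for $s$ outside a countable union of proper subvarieties of $S$, the field $\mathcal K(\X_s)$ has transcendence degree greater than $m-\dim S$.
Now let $m$ vary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(2) Call $X$ exceptional if $\mathcal K(X)$ has finite transcendence degree.
We claim that a projective family over a complex variety $S$ has only countably many exceptional fibers up to isomorphism.
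We use induction on $\dim S$, so we may assume that $S$ is smooth and irreducible.
If the period map is constant, all fibers are isomorphic by the Torelli theorem.
Otherwise, Proposition \ref{verygeneral} places the exceptional fibers over countably many subvarieties of smaller dimension, and the claim follows.
Countably many families contain all projective $K3$ surfaces, so (2) holds.

(1) Suppose first that $X$ is defined over a number field, and take $\xi_i$ and $v_i$ from Corollary \ref{triangular}.
Assume that $\sum_{i\le j}c_i\xi_i$ is decomposable over $\C$, with $c_i\in\Z$ and $c_j\ne0$.
This relation holds over a finitely generated extension $F$ of a number field $K'$ over which $\NS(X)$ and $\xi_1,\dots,\xi_j$ are defined.
The valuation $v_j|_{K'}$ extends to a discrete valuation of $F$.
Boundary maps commute with this extension up to the ramification index, and the geometric N\'eron--Severi group of the special fiber does not change.
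Hence $c_j\partial_{v_j}\xi_j=0$, a contradiction.

In general, $X$ is a fiber over a $\Qb$-generic point in a family $\X\to S$ defined over $\Qb$.
If the period map is constant, then $X$ is defined over a number field.
Otherwise, Proposition \ref{verygeneral} provides a $\Qb$-generic point $s\in S(\C)$ at which $\Phi$ has an image of infinite rank.
Then $\CH^2(\X_s,1)_\ind$ has infinite rank.
The surfaces $X$ and $\X_s$ are conjugate under an automorphism of $\C$, so their indecomposable parts are isomorphic.
\end{proof}

\section{General Eisenstein $K3$ surfaces}
In this section we prove Theorem \ref{general}.
We have $\dim S=n\ge1$, and $\HH_\tr$ is the variation $\EE$ with fiber $E_\Q$.
After shrinking $S$, we may assume that it is smooth, that the period map is a local isomorphism to the ball, and that $\xi$ defines a normal function $\nu$ in $\EE$.
The monodromy group of $\EE$ is a lattice in $U(n,1)$, so $(G/U)_\C=\SL(V)$.
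Since $\nu$ is non-torsion, Lemma \ref{group} gives $U=E_\Q$.

\subsection{The real regulator}
Let $\nu_\R(t)\in E_\R\cap F^1_t$ be the $(1,1)$-component of $\operatorname{Im}\tilde\nu(t)$.
It does not depend on the choice of $\tilde\nu$.
For a $\sigma$-stable subspace $N\subset E_\R$, consider the real analytic set
\[
Z_N=\{t\in\Delta: N\subset F^1_t\ \text{ and }\ \nu_\R(t)\in N\}.
\]
Let $\Sigma\subset S$ be the set of points which are non-isolated points of some $Z_N$.
We do not require $N$ to be rational, so $\Sigma$ is definable by (H3).

\begin{prop}\label{sigma}
The set $\Sigma$ is not Zariski dense in $S$.
\end{prop}
\begin{proof}
Suppose that it is.
By analytic cell decomposition \cite{DM}, $\Sigma$ contains a connected real analytic manifold which is Zariski dense in $S$.
By (H1) and Baire's theorem, it contains a Hodge generic point $s$.
The curve selection lemma gives a non-constant real analytic arc $\gamma$ through $s$ in some $Z_N$.
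Write $N_\C=N_V\oplus N_{\overline V}$ and $m=\dim N_V$.

\textit{Step 1: complexification.}
Let $\overline S$ be the complex conjugate variety.
It carries the conjugate variation $\overline\EE$ and the conjugate normal function.
These have the same local systems as before, and their Hodge data $F'^\bullet$, $\tilde\nu'$ are the complex conjugates of $F^\bullet$, $\tilde\nu$.
In particular $F^2\subset V$ and $F'^2\subset\overline V$.

Extend $\gamma$ holomorphically to a disk, and consider the holomorphic curve $\tau\mapsto(\gamma(\tau),\gamma(\bar\tau))$ in $S\times\overline S$.
Let $S'$ be the smooth locus of its Zariski closure, with projections $p_1,p_2$.
Let $Z\subset S'$ be a small smooth piece of the curve around a general real value of $\tau$.
The following conditions hold for real $\tau$, and hence on $Z$:
\begin{align}
F^2&\perp N, & (\tilde\nu-\tilde\nu')_V&\in F^2+N_V,\label{first}\\
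F'^2&\perp N, & (\tilde\nu-\tilde\nu')_{\overline V}&\in F'^2+N_{\overline V}.\label{second}
\end{align}
Each line consists of $m+(n-m)=n$ algebraic equations on the period point of the normal function $(\nu,\nu')$ in $p_1^*\EE\oplus p_2^*\overline\EE$.

\textit{Step 2: monodromy.}
Let $G'\subset G\times G$ be the connected monodromy group of $(\nu,\nu')$ on $S'$, and let $U'$ be its group of translations.
The closure of $p_1(S')$ contains $s$, so $p_1(S')$ contains Hodge generic points.
Thus $p_1^*\EE$ is irreducible, and by (H1) the first projection of $G'$ is normal in $G$.
This projection is not contained in $U$, because the period map is non-constant along $\gamma$.
So it maps onto $\SL(V)$, and being normal it contains $U$.
Hence $G'$ surjects onto the first factor $G$.
The same holds for the second factor.
In particular, $U'$ surjects onto both copies of $E_\Q$.

We will show that at least $\dim S'$ of the equations (\ref{first}) and (\ref{second}), pulled back to $G'_\C$ by the action on a period point of $Z$, have independent differentials at the identity.
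This contradicts Lemma \ref{AS}.

\textit{Step 3: the product case.}
Suppose that $(G'/U')_\C=\SL(V)\times\SL(V)$.
The two copies of $E_\C$ then have no common irreducible constituent, so $U'=E_\Q\oplus E_\Q$.
The two conditions on the left give $2m$ independent equations, and they are invariant under $U'$.
The two conditions on the right give $2(n-m)$ equations which are independent on $U'_\C$.
We obtain $2n\ge\dim S'$ independent equations.

\textit{Step 4: the diagonal case.}
Otherwise, by Goursat's lemma, both projections $(G'/U')_\C\to\SL(V)$ have finite kernel.
On a fiber of $p_1$, the variation $p_2^*\overline\EE$ therefore has finite monodromy, so its period map is locally constant.
Hence the fibers of $p_1$ are finite, and $\dim S'\le n$.

By Lemma \ref{group} and irreducibility, $U'$ is either $E_\Q\oplus E_\Q$ or the graph of an isomorphism of variations $\phi:p_1^*\EE\to p_2^*\overline\EE$.
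In the latter case, $\sigma^*$ acts by $\zeta$ on $F^2$ and by $\zeta^{-1}$ on $F'^2$.
So the morphism $\phi\sigma^*-(\sigma^*)^{-1}\phi$ kills $F^2$, and it vanishes by irreducibility.
Thus $\phi(V)=\overline V$.
In both cases, for each $u\in V$ there is $u'\in\overline V$ with $(u,u')\in U'_\C$.
Translation by this vector adds $u$ to $(\tilde\nu-\tilde\nu')_V$.
Hence the second condition in (\ref{first}) gives $n-m$ equations which are independent on $U'_\C$.
The first condition gives $m$ more, as in Step 3.
We obtain $n\ge\dim S'$ independent equations.
\end{proof}

\subsection{The exceptional points}
\begin{proof}[Proof of Theorem \ref{general}]
The zero set of $\nu_\R$ is definable, so it has finitely many isolated points.
Its other points lie in $\Sigma$, as we see by taking $N=0$.
Let $S^\circ$ be the complement of these isolated points and of the Zariski closure of $\Sigma$.
It is non-empty by Proposition \ref{sigma}.
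On $S^\circ$ we have $\nu_\R\ne0$, which proves (1).

Let $s\in S^\dep$, and put $N_s=\NS(\X_s)\cap E$.
Some non-trivial integral combination $(\alpha+\alpha'\sigma_*)\xi_s$ is decomposable, so $(\alpha+\alpha'\sigma_*)\nu_\R(s)\in N_s\otimes\R$.
The operator $\alpha+\alpha'\sigma_*$ is invertible on $E_\R$ and preserves $N_s\otimes\R$.
Hence
\[
\nu_\R(s)\in N_s\otimes\R .
\]
In particular $N_s\ne0$, so the Picard number exceeds $r$.

Now fix the discriminant of $\NS(\X_s)$.
The lattice $N_s$ is the orthogonal complement of $L$ in $\NS(\X_s)$, so it is negative definite of bounded discriminant.
By Minkowski's theorem, $N_s\otimes\R$ is spanned by at most $2n$ integral classes of bounded norm.
By \cite{CDK}, the pairs formed by a point $t\in S^\circ$ and $2n$ integral Hodge classes in $E_t$ with this bound make up an algebraic variety, finite over $S^\circ$.
Consider the subset where $\nu_\R(t)$ lies in the real span of these classes and their images under $\sigma^*$.
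It is definable, and it is discrete because $S^\circ\cap\Sigma=\emptyset$.
Hence it is finite, which proves (2).

Finally, suppose that everything is defined over $\Qb$ and that $s\in S^\dep$ is not a $\Qb$-point.
The conjugates of $s$ under $\mathrm{Aut}(\C/\Qb)$ are Zariski dense in a subvariety of positive dimension which meets $S^\circ$.
So infinitely many of them lie in $S^\circ$.
They all belong to $S^\dep$ and have isomorphic N\'eron--Severi lattices.
This contradicts (2), and (3) follows.
\end{proof}

\end{document}
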